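\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Aut}{\mathop{\mathrm{Aut}}}
\newcommand{\Gal}{\mathop{\mathrm{Gal}}}
\newcommand{\Fix}{\mathop{\mathrm{Fix}}}
\newcommand{\cyc}{\mathop{\mathrm{cyc}}}
\renewcommand{\wr}{\mathop{\mathrm{wr}}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}[theorem]{Hypothesis}

\begin{document}
\title[A local condition and finite correspondences]{A local condition on automorphisms of vertex-transitive graphs and the finiteness problem for correspondences on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study algebraic correspondences of degree $d$ with finite orbits on a curve $X$ of genus $g$ in characteristic zero. We show that the quotient map of such a correspondence is a map of degree at most $(d+g+1)^c$, followed either by an isomorphism or by a map whose Galois closure has genus at most one. Over a number field, this bounds the size of the orbits in terms of $d$, $g$ and the degree of the field. As a consequence, there are algorithms that compute the intersection of subfields of the function field of a curve, decide whether a polynomial $p(x,y)$ divides a difference $P(x)-Q(y)$ of non-constant rational functions, and decide whether the orbit of a quadrant walk with large steps is finite.

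The proof rests on a theorem in the spirit of Thompson and Wielandt, about automorphisms of a vertex-transitive graph that act trivially on the neighbourhood of almost every vertex they fix. We also give two families of examples, showing that the vertex stabilisers can be arbitrarily large and that the exponent $c$ is at least $2$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Let $X$ be a smooth irreducible projective curve over an algebraically closed field $\K$ of characteristic zero. A \emph{correspondence} on $X$ is a reduced curve $D\subseteq X\times X$, possibly reducible, with no component equal to a fibre of a projection. A function $f\in\K(X)$ is \emph{invariant} if $f(x)=f(x')$ for all $(x,x')\in D$. The invariant functions form a field $\K(X)^D$. This field does not change when we add to $D$ its transpose, so we always assume that $D$ is symmetric. The \emph{degree} of $D$ is the common degree of its two projections. We say that $D$ is \emph{finitary} if $\K(X)^D\neq\K$, and in this case we call $N=[\K(X):\K(X)^D]$ the \emph{order} of $D$. Equivalently, the generic point of $X$ has a finite class, of size $N$, in the equivalence relation generated by $D$.

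The classical instance is the closure theorem of Poncelet, where being finitary amounts to a point of an elliptic curve having finite order. The general notion was studied through Galois theory by Fried~\cite{Fried} in 1978, and more recently in~\cite{Bellaiche,Krishnamoorthy}. The basic question about it is the following.

\smallskip

\noindent\textbf{Problem~A. }{\em Is there an algorithm that decides whether a given correspondence is finitary?}

\medskip

This question has appeared in at least two other forms. In symbolic computation it is the problem of \emph{separating variables}: given $p\in\K[x,y]$, decide whether there are non-constant rational functions $P,Q$ with $P(x)=Q(y)$ on the curve $p=0$. For irreducible $p$, this asks for the intersection $\K(x)\cap\K(y)$ in the function field of the curve. When $P$ and $Q$ are required to be polynomials, the problem goes back to Fried and MacRae~\cite{FM} and was solved by Buchacher, Kauers and Pogudin~\cite{BKP}. For rational functions, Buchacher~\cite{Buchacher} gave a semi-algorithm, which need not terminate when there is no solution.

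In enumerative combinatorics it concerns walks in the quadrant with step polynomial $S$, a Laurent polynomial involving both $x$ and $y$. Call two pairs of algebraic functions of $x,y$ adjacent if they have a coordinate in common and give the same value of $S$. The \emph{orbit} of the walk is the connected component of $(x,y)$. The method of Bostan, Bousquet-M\'elou and Melczer~\cite{BBM} for walks with large steps requires this orbit to be finite. They give a procedure that halts when it is finite, and a sufficient condition for it to be infinite. Bonnet and Hardouin~\cite{BH} related the finiteness of the orbit to the separation of variables. In both settings, what is missing is a bound on $N$ that tells us when to stop.

Such a bound is a statement about symmetric graphs. The class of the generic point is the vertex set of a connected graph $\Delta$ whose valency is at most the degree of $D$, and a Galois group $G$ acts vertex-transitively on $\Delta$. If $G$ is primitive, then the Sims Conjecture, proved in~\cite{CPSS}, bounds the vertex stabiliser in terms of the valency. However, we have no control over either $G$ or its local action. Spiga~\cite{Spiga} proved a Thompson-Wielandt theorem in which the hypotheses concern only the local actions of a few chosen subgroups. The mechanism in~\cite[Section~2]{Spiga} has two steps: the local hypothesis forces certain elements that fix an arc to fix a whole neighbourhood, and connectivity then spreads this information over the graph. The examples in~\cite[Section~4]{Spiga} show that, without a local hypothesis, wreath products give arbitrarily large stabilisers.

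Our argument, which is loosely analogous, concerns the inertia subgroups of $G$. For these the local hypothesis is supplied by geometry: an inertia element fixing a vertex fixes its whole neighbourhood, unless $D$ ramifies at the corresponding point of $X$. As there are few such points, we need a form of the connectivity argument that tolerates a few exceptions. For an automorphism $h$ of a graph, let $\Fix(h)$ be the set of its fixed vertices, and let $\partial(h)$ be the set of $v\in\Fix(h)$ such that $h$ moves a neighbour of $v$.

\begin{theorem}\label{thm:graph}
There is an absolute constant $c_0$, and for each integer $k\geq 2$ a computable integer $L$ with $k\leq L\leq k^{c_0}$, for which the following holds. Let $\Delta$ be a finite connected vertex-transitive graph of valency at most $k$. Then $V\Delta$ has an $\Aut(\Delta)$-invariant partition into classes of size at most $9L^3$ such that every automorphism $h$ with $|\partial(h)|\leq k$ and $|\Fix(h)|\geq L$ fixes each class setwise.
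\end{theorem}

Our results on correspondences are stated in the following setting.

\begin{hyp}\label{hyp1}{\rm
Let $X$ have genus $g$, and let $D$ be a finitary correspondence on $X$ of degree $d$ and order $N$. Let $u:X\to Z$ be the map of curves with $\K(Z)=\K(X)^D$. Let $M$ be the Galois closure of $\K(X)/\K(Z)$, and put $G=\Gal(M/\K(Z))$.}
\end{hyp}

The main theorem says that $N$ can be large only because of a finite group of automorphisms of a rational or elliptic curve.

\begin{theorem}\label{thm:main}
There is an effectively computable absolute constant $c$ such that, under Hypothesis~\ref{hyp1}, the map $u$ factors as $X\to Y\to Z$, where
\begin{description}
\item[$(i)$] $X\to Y$ has degree at most $(d+g+1)^c$, and
\item[$(ii)$] either $Y=Z$, or the Galois closure of $Y\to Z$ has genus at most $1$.
\end{description}
\end{theorem}

Together with Merel's theorem~\cite{Merel}, this gives a bound that does not depend on the coefficients of $D$.

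\begin{theorem}\label{thm:arith}
There is a computable function $\Phi$ with the following property. Assume Hypothesis~\ref{hyp1}. Suppose that $\K$ is the algebraic closure of an extension $F$ of degree at most $\nu$ of $\Q(t_1,\ldots,t_n)$, where $n\geq 0$, and that $X$ and $D$ are defined over $F$. Then $N\leq\Phi(d,g,\nu)$.
\end{theorem}

In particular, Problem~A has a positive answer in each of its forms.

\begin{corollary}\label{cor:1}
Let $\K$ be the algebraic closure of $\Q(t_1,\ldots,t_n)$. There are algorithms for the following tasks.
\begin{description}
\item[$(i)$] Given $X$ and $D$, decide whether $D$ is finitary, and find generators of $\K(X)^D$.
\item[$(ii)$] Given generators over $\K$ of finitely many subfields of $\K(X)$, find generators of their intersection.
\item[$(iii)$] Given a non-constant $p\in\K[x,y]$ with no non-constant factor in $\K[x]$ or in $\K[y]$, decide whether there are non-constant rational functions $P,Q$ with $P(x)=Q(y)$ on the curve $p=0$.
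\item[$(iv)$] Given a step polynomial $S$ with coefficients in $\K$, decide whether the orbit of the walk is finite.
\end{description}
\end{corollary}

Theorem~\ref{thm:main} also describes the curves with separated variables that have a component of small degree.

\begin{corollary}\label{cor:2}
Let $p\in\K[x,y]$ be irreducible of degree $m$, and let $P,Q$ be non-constant rational functions with $P(x)=Q(y)$ on the curve $p=0$. Then there are rational functions $R,P_1,P_2,Q_1,Q_2$ with
$$P=R\circ P_1\circ P_2\qquad\textrm{and}\qquad Q=R\circ Q_1\circ Q_2,$$
such that $P_1(P_2(x))=Q_1(Q_2(y))$ on the curve $p=0$, the functions $P_2$ and $Q_2$ have degree at most $(m^2+1)^c$, and the Galois closures of $P_1$ and $Q_1$ have genus at most $1$.
\end{corollary}

For polynomials $P,Q$ and $m\leq2$, an explicit classification is due to Bilu~\cite{Bilu}. Galois closures of genus at most $1$ also appear in the work of Pakovich~\cite{Pakovich}, in a different situation: there $P$ is fixed and the degree of $Q$ grows. In Corollary~\ref{cor:2} neither degree is restricted. As far as we know, neither Theorem~\ref{thm:main} nor a terminating procedure for Problem~A was available before. Our proofs do not use the Classification of Finite Simple Groups. The value of $c$ that they give is very large, and we make no claim about positive characteristic or about varieties of higher dimension.

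Neither factor in Theorem~\ref{thm:main} can be omitted. In fact the wreath products of~\cite{Spiga} have counterparts among correspondences on the projective line.

\begin{theorem}\label{thm:2}
Let $\K=\C$ and $X=\PP^1$.
\begin{description}
\item[$(i)$] For all $r\geq2$ and $m\geq5$, there is a finitary correspondence of degree $2r$ and order $rm$ with $G\cong\Sym(r)\wr C_m$. The genus of $M$ tends to infinity with $m$, and $G_{v,w}^{[1]}\cong\Sym(r)^{m-4}$ for each arc $(v,w)$ of $\Delta$.
\item[$(ii)$] For infinitely many $d$, there is a finitary correspondence of degree $d$ such that every factorisation of $u$ satisfying Theorem~\ref{thm:main}~$(ii)$ has $\deg(X\to Y)>d^2/8$.
\end{description}
\end{theorem}

\subsection{Structure of the paper}
Section~\ref{sec:2} contains seven lemmas. The first five concern graphs, and the last two translate correspondences into graphs. Lemma~\ref{lemma:iso} is the isoperimetric argument of~\cite{BS,CS}. The principle behind Lemmas~\ref{lemma:scale} and~\ref{lemma:thin}, that a vertex-transitive graph with a small separator between two large sets looks like a cycle, is due to DeVos and Mohar~\cite{DeVM}; see also~\cite{BFT}. We prove directly the statement about automorphisms that we need. Theorems~\ref{thm:graph},~\ref{thm:main} and~\ref{thm:arith} and the two corollaries are proved in Section~\ref{sec:3}. The use there of fixed point estimates in the Riemann-Hurwitz formula follows Guralnick and Thompson~\cite{GT}. The examples for Theorem~\ref{thm:2} are in Section~\ref{sec:4}.

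\subsection{Notation}\label{sec:not}
For a connected vertex-transitive graph $\Delta$, we write $V\Delta$ for the vertex set, $\delta$ for the distance, $B(v,r)$ for the ball of radius $r$ about $v$, and $\beta(r)$ for the size of this ball. The components of a set of vertices are those of the subgraph it induces. For $G\leq\Aut(\Delta)$ and an arc $(v,w)$, the group $G_{v,w}^{[1]}$ consists of the elements of $G$ fixing all the neighbours of $v$ and of $w$. The number of cycles of a permutation $\sigma$, including those of length $1$, is $\cyc(\sigma)$.

Given a correspondence $D$ on $X$, let $\Omega$ be an algebraic closure of $\K(X)$. The points $v\in X(\Omega)\setminus X(\K)$ correspond to the $\K$-embeddings $f\mapsto f(v)$ of $\K(X)$ in $\Omega$. The \emph{generic point} $\eta$ corresponds to the inclusion. Join two distinct such points $v,w$ when $(v,w)\in D(\Omega)$. The group $\Aut(\Omega/\K)$ acts vertex-transitively on the resulting graph, whose valency is at most the degree of $D$. The component containing $\eta$ is called \emph{the graph of $D$}. Versions of this graph are used in~\cite{BH,Krishnamoorthy}.

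\section{Lemmata}\label{sec:2}
In Lemmas~\ref{lemma:0}--\ref{lemma:thin}, $\Delta$ is a finite connected vertex-transitive graph with $N$ vertices. We start with the connectivity argument in its exact form.

\begin{lemma}\label{lemma:0}
Let $h\neq1$ be an automorphism of $\Delta$. Then every component of $\Fix(h)$ meets $\partial(h)$. In particular, if $h$ has prime order $p$ and fixes a vertex, then $p$ is at most the valency of $\Delta$.
\end{lemma}

\begin{proof}
A component of $\Fix(h)$ that misses $\partial(h)$ contains all the neighbours of its vertices. So it equals $V\Delta$, and $h=1$. For the second statement, $h$ has a cycle of length $p$ on the neighbourhood of any vertex of $\partial(h)$.
\end{proof}

In the next lemma we use a theorem of Bochert and Babai~\cite{Babai}, see~\cite[Theorems~5.3A and~5.4A]{DM}: in a primitive group of degree $m$ not containing $\Alt(m)$, every non-identity element moves at least $(\sqrt m-1)/2$ points.

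\begin{lemma}\label{lemma:small}
Suppose that $\Delta$ has valency at most $s$, where $s\geq2$. If $H\leq\Aut(\Delta)$ is generated by elements each moving at most $s$ vertices, then every $H$-orbit has size at most $9s^3$.
\end{lemma}

\begin{proof}
Let $O$ be an $H$-orbit with $|O|>1$. Choose an $H$-invariant partition of $O$ into $m\geq2$ blocks, possibly singletons, on which $H$ acts primitively. Some generator moves a block. Hence the blocks have size at most $s$, and the primitive group has a non-identity element moving at most $s$ points.

Suppose that $m>(2s+1)^2$. Then the primitive group contains $\Alt(m)$. Choose a prime $p$ with $s<p\leq2s$. As $p$ divides $|\Alt(m-1)|$, the stabiliser in $H$ of a block contains an element of order $p$. The block has fewer than $p$ vertices, so this element fixes a vertex, contradicting Lemma~\ref{lemma:0}. Therefore $|O|\leq s(2s+1)^2\leq9s^3$.
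\end{proof}

We say that a set $A\subseteq V\Delta$ is \emph{$k$-separated} if $|A|\leq N/2$ and some set of at most $k$ vertices meets every path from $A$ to $V\Delta\setminus A$.

\begin{lemma}\label{lemma:iso}
Let $A$ be $k$-separated, and suppose that $r=\lceil|A|/(2k)\rceil-2$ is non-negative. Then $\Delta$ has diameter greater than $r$, and $\beta(s)\leq8k(2s+1)$ for all integers $s$ with $0\leq s\leq r/2$.
\end{lemma}

\begin{proof}
Choose uniformly at random a vertex $v$, then a vertex $w\in B(v,r)$, and then a geodesic from $v$ to $w$. The distribution of this path is $\Aut(\Delta)$-invariant. So every vertex lies on it with the same probability, which is at most $(r+1)/N$. Since $A$ is $k$-separated, the probability that $v\in A$ and $w\notin A$ is at most $k(r+1)/N<|A|/(2N)$. If $\beta(r)\geq2|A|$, then this probability is at least $|A|/(2N)$. Hence $\beta(r)<2|A|$. As $2|A|\leq N$, the diameter is greater than $r$. Moreover $\beta(r)<4k(r+2)$.

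Take a geodesic of length $r$ starting at a vertex $v$. Consider the balls of radius $s$ about those of its vertices whose distance from $v$ is a multiple of $2s+1$ and is at most $r-s$. These balls are disjoint and lie in $B(v,r)$. Their number is at least
$$\frac{r-s+1}{2s+1}\geq\frac{r+2}{2(2s+1)},$$
and the bound on $\beta(s)$ follows.
\end{proof}

For $k\geq2$, let $J$ be the least integer with $(442/441)^J>24k$, and define
\begin{equation}\label{eq:L}
t=3\cdot441^J,\qquad L=9k^2t.
\end{equation}
Since $t\leq1323(24k)^{2700}$, we have $k\leq L\leq k^{c_0}$ for an effective absolute constant $c_0$.

\begin{lemma}\label{lemma:scale}
Suppose that $\Delta$ has a $k$-separated set of size at least $L$. Then there is an integer $s\geq1$ such that, for $R=441s+220$, the diameter of $\Delta$ is at least $2R$, and
$$\beta(R)<442\beta(s),\qquad\beta(R)\leq8kt.$$
\end{lemma}

\begin{proof}
As $L\geq2k(t+2)$, Lemma~\ref{lemma:iso} applies with $r\geq t$. Put $s_j=(3\cdot441^j-1)/2$, so that $s_0=1$, $s_{j+1}=441s_j+220$ and $2s_J+1=t$. The diameter is greater than $2s_J$, and
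$$\beta(s_J)\leq8kt=24k\cdot441^J<442^J.$$
Hence $\beta(s_{j+1})<442\beta(s_j)$ for some $j<J$. We take $s=s_j$.
\end{proof}

\begin{lemma}\label{lemma:thin}
Let $s\geq1$ and $R=441s+220$. Suppose that $\Delta$ has diameter at least $2R$ and that $\beta(R)<442\beta(s)$. Then $V\Delta$ has an $\Aut(\Delta)$-invariant partition into classes of size at most $\beta(R)$ with the following property. If $h\in\Aut(\Delta)$ and some component of $\Fix(h)$ has more than $\beta(R)$ vertices, then $h$ fixes each class setwise.
\end{lemma}

\begin{proof}
Set $a=4s$ and $r=100a$. For vertices $w,w'$, let $\Lambda(w,w')$ be the symmetric difference of $B(w,r)$ and $B(w',r)$. Write $w\approx w'$ if $\delta(w,w')\leq3a$ and
\begin{equation}\label{eq:bal}
|B(p,r)\cap B(w,r)|=|B(p,r)\cap B(w',r)|\qquad\textrm{for every }p\in\Lambda(w,w').
\end{equation}
This relation is reflexive, symmetric and $\Aut(\Delta)$-invariant. We describe it near an arbitrary vertex $v$.

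By vertex-transitivity there is a geodesic $(\gamma_{-R},\ldots,\gamma_R)$ with $\gamma_0=v$. The $441$ balls $B(\gamma_{j(2s+1)},s)$, for $|j|\leq220$, are disjoint and lie in $B(v,R)$. Let $U=B(v,110a)$. For $p\in U$, the ball $B(p,s)$ also lies in $B(v,R)$. Since $\beta(R)<442\beta(s)$, it meets one of the $441$ balls. So we can choose an integer $\theta(p)$ with $\delta(p,\gamma_{\theta(p)})\leq2s$. We take $\theta(\gamma_j)=j$ whenever $\gamma_j\in U$. Then
\begin{equation}\label{eq:qi}
\bigl|\,\delta(p,q)-|\theta(p)-\theta(q)|\,\bigr|\leq a\qquad\textrm{for all }p,q\in U.
\end{equation}
Define
$$E_+=\{p\in U\mid |\theta(p)-r|\leq12a\},\qquad E_-=\{p\in U\mid|\theta(p)+r|\leq12a\}.$$
By~\eqref{eq:qi}, two vertices in the same one of these sets are at distance at most $25a$, and two vertices in different ones are at distance at least $175a$. For $w\in B(v,10a)$, put $\lambda(w)=|B(w,r)\cap E_+|$.

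\smallskip

\noindent\textsc{Claim. }For $w,w'\in B(v,10a)$, we have $w\approx w'$ if and only if $\lambda(w)=\lambda(w')$.

\smallskip

\noindent For $w\in B(v,10a)$ we have $|\theta(w)|\leq11a$ and $B(w,r)\subseteq U$. By~\eqref{eq:qi}, the ball $B(w,r)$ contains every $p\in U$ with $|\theta(p)|<88a$ and no $p\in U$ with $|\theta(p)|>112a$. So the set $B(w,r)\setminus(E_+\cup E_-)$ does not depend on $w$, and
\begin{equation}\label{eq:ends}
\Lambda(w,w')\subseteq E_+\cup E_-\qquad\textrm{for all }w,w'\in B(v,10a).
\end{equation}
As all balls of radius $r$ have the same size, $\lambda(w)+|B(w,r)\cap E_-|$ does not depend on $w$ either. For $p\in E_\pm$, the ball $B(p,r)$ contains $E_\pm$ and misses $E_\mp$. Hence
$$|B(p,r)\cap B(w,r)|-|B(p,r)\cap B(w',r)|=\pm(\lambda(w)-\lambda(w')).$$
Thus~\eqref{eq:bal} is equivalent to $\lambda(w)=\lambda(w')$, both being true when $\Lambda(w,w')$ is empty.

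It remains to show that $\lambda(w)=\lambda(w')$ implies $\delta(w,w')\leq3a$. Suppose that $\delta(w,w')>3a$. By~\eqref{eq:qi} we may assume that $\theta(w')>\theta(w)+2a$. If $p\in B(w,r)\cap E_+$, then
$$\theta(w')<\theta(p)\leq\theta(w)+r+a<\theta(w')+r-a,$$
and so $p\in B(w',r)$. Moreover, $j=\theta(w')+r-a$ lies between $88a$ and $110a$, so $\gamma_j\in E_+$. By~\eqref{eq:qi}, $\gamma_j$ lies in $B(w',r)$ but not in $B(w,r)$. Therefore $\lambda(w')>\lambda(w)$.~$\blacksquare$

\smallskip

If $w\approx v$ and $v\approx w'$, then the Claim gives $w\approx w'$. As $v$ is arbitrary, $\approx$ is an equivalence relation. Its classes have size at most $\beta(3a)\leq\beta(R)$.

Now let $h$ be as in the statement. The set $\{v\in V\Delta\mid v^h\approx v\}$ contains $\Fix(h)$, so it has a component $C$ with more than $\beta(R)$ vertices. We show that $C$ contains every neighbour $w$ of every $v\in C$. This gives $C=V\Delta$, as required.

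We use the notation above for the vertex $v$. Since $C$ is connected and $|C|>\beta(r)$, there is $q\in C$ with $\delta(v,q)=r$. Then $q\in E_+\cup E_-$ and $\delta(q,q^h)\leq3a$. The vertices $v,w,v^h,w^h$ lie in $B(v,10a)$. Let $p\in\Lambda(w,v)$. Then $p^h\in\Lambda(w^h,v^h)$, so by~\eqref{eq:ends} both $p$ and $p^h$ lie in $E_+\cup E_-$. Also $\delta(p^h,q)$ differs from $\delta(p^h,q^h)=\delta(p,q)$ by at most $3a$. Each of these distances is at most $25a$ or at least $175a$, according as the vertex lies in the same set $E_\pm$ as $q$ or not. Hence $p\in E_+$ if and only if $p^h\in E_+$. It follows that
$$\lambda(w^h)-\lambda(v^h)=\lambda(w)-\lambda(v).$$
As $v^h\approx v$, the Claim gives $\lambda(v^h)=\lambda(v)$. So $\lambda(w^h)=\lambda(w)$ and $w^h\approx w$. Thus $w\in C$.
\end{proof}

We now turn to correspondences. The next lemma is essentially in~\cite{BH,Fried}.

\begin{lemma}\label{lemma:dict}
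A correspondence $D$ is finitary if and only if its graph $\Delta$ is finite. In this case $V\Delta$ is the set of all $\K(X)^D$-embeddings of $\K(X)$ in $\Omega$. Moreover, if $f_1,\ldots,f_l$ generate $\K(X)$ over $\K$, then $\K(X)^D$ is generated over $\K$ by the coefficients of the polynomial
$$\Pi=\prod_{v\in V\Delta}\bigl(T-U_1f_1(v)-\cdots-U_lf_l(v)\bigr)\in\Omega[T,U_1,\ldots,U_l].$$
\end{lemma}

\begin{proof}
Write $E=\K(X)^D$. Each component of $D$ has a generic point of the form $(\eta,w)$. So $f\in\K(X)$ lies in $E$ if and only if $f(v)=f(\eta)$ for every $v\in V\Delta$. In particular, if $E\neq\K$, then $|V\Delta|\leq[\K(X):E]<\infty$.

Suppose that $\Delta$ is finite. An element of $\Aut(\Omega/\K)$ sending $\eta$ into $V\Delta$ preserves $V\Delta$, and hence fixes $\Pi$. Applying this to the elements fixing $\eta$, we see that the coefficients of $\Pi$ lie in $\K(X)$. Applying it to the others, we see that they lie in $E$. Let $E'$ be the field they generate over $\K$. The group $\Aut(\Omega/E')$ permutes the linear factors of $\Pi$, so it sends $\eta$ into $V\Delta$. Therefore $E'\neq\K$ and
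$$[\K(X):E']\leq|V\Delta|\leq[\K(X):E].$$
As $E'\subseteq E$, equality holds throughout.
\end{proof}

Thus, under Hypothesis~\ref{hyp1}, the graph $\Delta$ has $N$ vertices, and $G$ is a vertex-transitive subgroup of $\Aut(\Delta)$. For each point $z\in Z$, choose a place of $M$ above $z$. Its inertia group is cyclic, and we let $\sigma_z\in G$ be a generator. The cycles of $\sigma_z$ on $V\Delta$ correspond bijectively to the points of $u^{-1}(z)$, and their lengths are the ramification indices. The following lemma is our local condition.

\begin{lemma}\label{lemma:local}
Under Hypothesis~\ref{hyp1}, we have $|\partial(\sigma_z^e)|\leq2ed(d+g)$ for all $z\in Z$ and $e\geq1$.
\end{lemma}

\begin{proof}
Let $D_1,D_2,\ldots$ be the normalisations of the components of $D$. Let $g_j$ be the genus of $D_j$, and let $a_j,b_j$ be the degrees of its two projections. The Castelnuovo-Severi inequality~\cite[Theorem~3.11.3]{Stichtenoth} gives $g_j\leq a_jg+b_jg+(a_j-1)(b_j-1)$. By the Riemann-Hurwitz formula, the number of branch points of the first projection $D_j\to X$ is at most
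$$2g_j-2-a_j(2g-2)\leq2b_j(g+a_j-1).$$
Since $\sum_jb_j=d$, the set $\Sigma\subseteq X$ of all these branch points has size at most $2d(d+g)$.

Put $I=\langle\sigma_z\rangle$. Let $v\in\partial(\sigma_z^e)$, and let $w$ be a neighbour of $v$ moved by $\sigma_z^e$. The fixed field of $G_v$ is the image of $\K(X)$ under $v$. The fixed field of $G_{v,w}$ is the compositum of the images under $v$ and $w$. As $(v,w)$ is a generic point of some $D_j$, this extension of fields is the first projection $D_j\to X$. Its ramification index at the chosen place is $|I_v:I_{v,w}|$, which is greater than $1$. So the cycle of $\sigma_z$ through $v$ corresponds to a point of $\Sigma$. The length of this cycle divides $e$, and therefore $|\partial(\sigma_z^e)|\leq e|\Sigma|$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:graph},~\ref{thm:main} and~\ref{thm:arith} and of the corollaries}\label{sec:3}

\noindent\emph{Proof of Theorem~\ref{thm:graph}. }
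Let $t$ and $L$ be as in~\eqref{eq:L}. Let $\mathcal{H}$ be the set of automorphisms $h\neq1$ with $|\partial(h)|\leq k$ and $|\Fix(h)|\geq L$. Then $\langle\mathcal{H}\rangle$ is normal in $\Aut(\Delta)$. If every element of $\mathcal{H}$ moves at most $L$ vertices, then by Lemma~\ref{lemma:small} the orbits of $\langle\mathcal{H}\rangle$ form the required partition.

Suppose that some $h\in\mathcal{H}$ moves more than $L$ vertices. Every path between $\Fix(h)$ and its complement meets $\partial(h)$. So the smaller of these two sets is $k$-separated and has size at least $L$. Take $s$ and $R$ from Lemma~\ref{lemma:scale}, and take the partition from Lemma~\ref{lemma:thin}. Its classes have size at most $\beta(R)\leq8kt<L$. For each $h'\in\mathcal{H}$, Lemma~\ref{lemma:0} shows that $\Fix(h')$ has at most $k$ components. One of them has at least $L/k=9kt>\beta(R)$ vertices, and hence $h'$ fixes each class setwise.\qed

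\medskip

\noindent\emph{Proof of Theorem~\ref{thm:main}. }
Apply Theorem~\ref{thm:graph} to the graph $\Delta$ of $D$, with $k=12d(d+g)$. Note that $g\leq L$. Choose the absolute constant $c$ so that $\max(9L^3,2000L)\leq(d+g+1)^c$. If $N\leq2000L$, we take $Y=Z$. So assume that $N>2000L$.

Let $\K(Y)$ be the fixed field of the setwise stabiliser in $G$ of the class of $\eta$. The degree of $X\to Y$ is the size of this class, so~$(i)$ holds. Let $H$ be the kernel of the action of $G$ on the set of classes, and put $\overline G=G/H$. The Galois closure of $Y\to Z$ is the curve $W$ whose function field is the fixed field of $H$. We must show that $W$ has genus $g_W\leq1$.

For $z\in Z$, let $e(z)$ be the least $e\in\{1,\ldots,6\}$ with $|\Fix(\sigma_z^e)|\geq L$, and put $e(z)=7$ if there is no such $e$. By Lemma~\ref{lemma:local} and Theorem~\ref{thm:graph},
\begin{equation}\label{eq:power}
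\sigma_z^{e(z)}\in H\qquad\textrm{whenever }e(z)\leq6.
\end{equation}
For each $j<e(z)$, the permutation $\sigma_z$ has fewer than $L$ cycles of length $j$. Hence
$$\cyc(\sigma_z)\leq\frac N{e(z)}+6L.$$
Let $z_1,\ldots,z_r$ be the points with $e(z)\geq2$, which are among the branch points of $u$. Write $e_i=e(z_i)$, and let $g_Z$ be the genus of $Z$. The Riemann-Hurwitz formula for $u$ reads $2g-2=N(2g_Z-2)+\sum_z(N-\cyc(\sigma_z))$. Discarding the terms with $e(z)=1$, we obtain
$$2g_Z-2+\sum_{i=1}^r\left(1-\frac1{e_i}-\frac{6L}N\right)\leq\frac{2g-2}N<0.001.$$
As $6L/N<0.003$, each summand exceeds $0.497$, and so $r\leq4$. Therefore
$$\chi=2g_Z-2+\sum_{i=1}^r\left(1-\frac1{e_i}\right)<0.013<\frac1{42}.$$
By the classical computation behind Hurwitz's bound, a positive number of this form is at least $1/42$. Thus $\chi\leq0$.

By~\eqref{eq:power}, the cover $W\to Z$ is unramified outside $z_1,\ldots,z_r$. If $\overline e_i$ denotes the order of $\sigma_{z_i}$ in $\overline G$, then
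$$\frac{2g_W-2}{|\overline G|}=2g_Z-2+\sum_{i=1}^r\left(1-\frac1{\overline e_i}\right).$$

\noindent\textsc{Case $e_i\leq6$ for every $i$. }By~\eqref{eq:power}, $\overline e_i$ divides $e_i$. So the right-hand side is at most $\chi$, and $g_W\leq1$.

\noindent\textsc{Case $e_i=7$ for some $i$. }Since $\chi\leq0$, we have $g_Z=0$, and either $r\leq2$, or $r=3$ and $(e_1,e_2,e_3)$ is a permutation of $(2,2,7)$. In the latter case two of the $\overline e_i$ are at most $2$, by~\eqref{eq:power}. In both cases the right-hand side is negative, and $g_W=0$.\qed

\medskip

\noindent\emph{Proof of Theorem~\ref{thm:arith}. }
In this proof, ``bounded'' means bounded above by a computable function of $d$, $g$ and $\nu$. We keep the notation of the previous proof. We may assume that $N>2000L$. Since $N\leq9L^3|\overline G|$, it suffices to bound $|\overline G|$, and we may assume that $|\overline G|>60$.

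The field $\K(Z)=\K(X)^D$ is a $\Gal(\K/F)$-invariant subspace of $\K\otimes_FF(X)$. So $\K(Z)=\K\otimes_FE_0$, where $E_0=\K(Z)\cap F(X)$. Thus $V\Delta$ is the set of $E_0$-embeddings of $F(X)$ in $\Omega$. As $D$ is defined over $F$, the group $\Gal(\Omega/E_0)$ acts on $\Delta$ by automorphisms, and hence permutes the classes. Let $\overline A$ be the group it induces on the set of classes. Then $\overline A=\Gal(W_0/E_0)$ for a field $W_0$ with $\K W_0=\K(W)$. If $F_1$ is the algebraic closure of $F$ in $W_0$, then $\overline G=\Gal(W_0/F_1E_0)$ and $[F_1:F]=|\overline A:\overline G|$. In particular, $W$ and the action of $\overline G$ on it are defined over $F_1$.

If $g_W=0$, then $\overline G$ is cyclic or dihedral, and we let $T$ be its largest cyclic subgroup. If $g_W=1$, we let $T$ be the group of translations in $\overline G$, which consists of the identity and the elements fixing no point of $W$. In both cases $T$ is abelian, is normal in $\overline A$, and has index at most $6$ in $\overline G$.

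\smallskip

\noindent\textsc{Claim. }$[F_1:F]$ is bounded.

\smallskip

\noindent The group $\overline A$ acts faithfully on the quotient graph whose vertices are the classes. This graph is connected and has valency at most $9L^3d$. Let $v$ be one of its vertices. Since $T$ has at most $6$ orbits, every ball of radius $5$ meets every $T$-orbit. Consequently $T$ is generated by its elements $\tau$ with $\delta(v,v^\tau)\leq11$.

Suppose that $\alpha\in\overline A$ fixes $B(v,16)$ pointwise. For each such generator $\tau$, the elements $\tau$ and $\alpha^{-1}\tau\alpha$ of $T$ agree on $B(v,5)$. As $T$ is abelian, they agree on every $T$-orbit, and so they are equal. Thus $\alpha$ centralises $T$ and fixes a vertex in every $T$-orbit, which gives $\alpha=1$. Since $\overline G$ is transitive, we get $|\overline A:\overline G|\leq|\overline A_v|\leq|B(v,16)|!$.~$\blacksquare$

\smallskip

Hence $m=[F_1:\Q(t_1,\ldots,t_n)]$ is bounded. Suppose that $g_W=0$. A generator of $T$ has two fixed points on $W$, and they are defined over an extension of $F_1$ of degree at most $2$. It acts on the tangent line at either point by a primitive $|T|$th root of unity. So $\varphi(|T|)\leq2m$, where $\varphi$ is Euler's function, and $|T|$ is bounded.

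Suppose that $g_W=1$. Then $T$ is a finite group of $F_1$-rational points on the Jacobian of $W$. The Jacobian and these points extend to an elliptic scheme with torsion sections, over a finite \'etale cover of degree $m$ of a non-empty open subset of $\mathbb{A}^n_\Q$. We specialise at a point lying above a rational point. In characteristic zero, specialisation is injective on torsion. So $T$ embeds in the group of points of an elliptic curve over a number field of degree at most $m$. By the theorem of Merel~\cite{Merel}, made effective by Parent~\cite{Parent}, the torsion subgroup of such a group has order at most a computable function of $m$. So $|T|$ is again bounded.\qed

\medskip

\noindent\emph{Proof of Corollary~\ref{cor:1}. }
$(i)$ The equations of $X$ and $D$ have coefficients in a finite extension $F$ of $\Q(t_1,\ldots,t_n)$, so we can compute $d$, $g$, $\nu$ and $\Phi(d,g,\nu)$. The neighbours of a vertex of $\Delta$ are found by solving polynomial equations in the computable algebraically closed field $\Omega$. Compute the balls $B(\eta,j)$ for $j=0,1,\ldots$, until two consecutive balls are equal or one has more than $\Phi(d,g,\nu)$ vertices. One of these two events must occur. In the first case $\Delta$ is finite, and Lemma~\ref{lemma:dict} provides generators of $\K(X)^D$. In the second case $\K(X)^D=\K$, by Theorem~\ref{thm:arith} and Lemma~\ref{lemma:dict}.

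$(ii)$ We may assume that no subfield is $\K$, so that the subfields are given by maps of curves $X\to X_i$. Let $D$ be the union of the reduced fibre products $X\times_{X_i}X$. Then $\K(X)^D=\bigcap_i\K(X_i)$, and~$(i)$ applies.

$(iii)$ Let $C$ be the closure of the curve $p=0$ in $\PP^1\times\PP^1$, and define
\begin{equation}\label{eq:Dp}
D_p=\{(x,x')\mid(x,y)\in C\textrm{ and }(x',y)\in C\textrm{ for some }y\}.
\end{equation}
This is a correspondence on $\PP^1$ of degree at most $\deg_xp\cdot\deg_yp$. A function $P$ is invariant if and only if it takes the same value at all the roots of $p$ over $\K(y)$. This common value then lies in $\K(y)$. So the invariant functions are exactly those $P$ for which $P(x)=Q(y)$ on $C$ for some $Q$, and~$(i)$ applies.

$(iv)$ Put $s=S(x,y)$, and let $\K'$ be the algebraic closure of $\K(s)$. Since $S$ involves $y$, the element $x$ is transcendental over $\K'$. Multiply $S(\xi,\zeta)-s$ by a monomial to obtain a polynomial $p\in\K'[\xi,\zeta]$ divisible by neither $\xi$ nor $\zeta$. Suppose that $\xi-\alpha$ divides $p$. Then $S(\alpha,\zeta)=s$ identically. So $\alpha$ is a root of the non-zero coefficient in $S$ of some $\zeta^j$ with $j\neq0$. This gives $\alpha\in\K$ and then $s\in\K$, which is absurd. Thus $p$ has no non-constant factor in $\K'[\xi]$, and similarly none in $\K'[\zeta]$. The orbit of the walk consists of the zeros of $p$ whose first coordinate is a vertex of the graph of $D_p$, where we take $x$ as the generic point. So the orbit is finite if and only if this graph is finite, and~$(i)$ applies over $\K'$.\qed

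\medskip

\noindent\emph{Proof of Corollary~\ref{cor:2}. }
As $P$ and $Q$ are non-constant, $p$ involves both variables. By L\"uroth's theorem, the subfield $\K(x)\cap\K(y)$ of the function field of $p=0$ is generated by one element $P_0(x)=Q_0(y)$. So $P=R\circ P_0$ and $Q=R\circ Q_0$ for some rational function $R$. The correspondence~\eqref{eq:Dp} has degree at most $m^2$ and field of invariants $\K(P_0)$. Theorem~\ref{thm:main}, with $g=0$, gives the required factorisation $P_0=P_1\circ P_2$, where $P_1$ has degree $1$ if $Y=Z$. The same argument with the variables interchanged applies to $Q_0$.\qed

\section{The constructions}\label{sec:4}
Here we prove Theorem~\ref{thm:2}. The graphs in the first family are lexicographic products of a cycle with an edgeless graph, and those in the second are Johnson graphs.

\medskip

\noindent\emph{Proof of Theorem~\ref{thm:2}~$(i)$. }
Let $f\in\C[x]$ have degree $r$ and $r-1$ distinct finite critical values. Its monodromy group is transitive and generated by transpositions, so it is $\Sym(r)$. After adding a suitable constant to $f$, we may assume that these critical values have distinct non-zero absolute values. Let $\omega$ be a primitive $m$th root of unity, and let $D$ be the curve
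$$\bigl(f(x')-\omega f(x)\bigr)\bigl(f(x)-\omega f(x')\bigr)=0.$$
Then $D$ has degree $2r$. The vertex set of $\Delta$ is the union of the $m$ blocks $\{v\mid f(v)=\omega^if(\eta)\}$, for $i\in\mathbb{Z}/m\mathbb{Z}$, each of size $r$. Two vertices are adjacent exactly when they lie in consecutive blocks. Hence $N=rm$ and $u=f^m$, and $G\leq\Sym(r)\wr C_m$.

The branch points of $u$ are $0$, $\infty$ and the $m$th powers of the finite critical values of $f$. The inertia groups above $0$ and $\infty$ have orders $m$ and $rm$. Above each of the other $r-1$ points, the inertia group is generated by a transposition inside a block. As $G$ is transitive on the blocks and the stabiliser of a block induces $\Sym(r)$ on it, we get $\Sym(r)^m\leq G$. Therefore $G=\Sym(r)\wr C_m$.

The neighbours of two adjacent vertices $v,w$ fill four consecutive blocks, so $G_{v,w}^{[1]}\cong\Sym(r)^{m-4}$. Finally, the genus $g_M$ of $M$ satisfies
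$$2g_M-2=|G|\left(\frac{r-1}2-\frac1m-\frac1{rm}\right)\geq\frac{|G|}5,$$
and so it tends to infinity with $m$.\qed

\medskip

\noindent\emph{Proof of Theorem~\ref{thm:2}~$(ii)$. }
Let $n\geq5$, and let $x_1,\ldots,x_n$ be the roots of $x^{n-1}(x-1)=t$ over $\C(t)$. The inertia groups are generated by an $n$-cycle, an $(n-1)$-cycle and a transposition. So the Galois group is $2$-transitive and contains a transposition, and hence it is $\Sym(n)$. For $\lambda=x_2/x_1$ we have
$$x_1=\frac{1-\lambda^{n-1}}{1-\lambda^n},$$
so that $\C(x_1,x_2)=\C(\lambda)$. By L\"uroth's theorem, the fixed field of the stabiliser of the set $\{x_1,x_2\}$ is the function field of a curve $X\cong\PP^1$.

The $\C(t)$-embeddings of $\C(X)$ correspond to the $2$-subsets of $\{1,\ldots,n\}$. Let $D$ be the correspondence with generic point $(\{1,2\},\{1,3\})$. It is symmetric and has degree $d=2(n-2)$. In its graph, two $2$-subsets are adjacent when they share exactly one point. As any two $2$-subsets are joined by a path, we have $\C(X)^D=\C(t)$ and $N=n(n-1)/2>d^2/8$.

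The group $\Sym(n)$ is primitive on $2$-subsets, so every factorisation of $u$ has $Y=X$ or $Y=Z$. A finite group of automorphisms of a curve of genus at most $1$ is soluble or isomorphic to $\Alt(5)$. Hence $Y=X$ does not satisfy Theorem~\ref{thm:main}~$(ii)$. Therefore $Y=Z$ and $\deg(X\to Y)=N>d^2/8$.\qed

\end{document}
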